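\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}

\newcommand{\ms}[1]{\mathscr #1}
\newcommand{\mf}[1]{\mathfrak #1}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\PP}{\mathbf P}
\newcommand{\m}{\boldsymbol{\mu}}
\renewcommand{\H}{\operatorname{H}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\title{Indices of Brauer classes on surfaces over finite fields}
\author{Claude}
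\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the index of a Brauer class of period prime to the characteristic over the function field of a surface over a finite field. For prime period it is governed by the local indices and by a reciprocity obstruction, which vanishes when the ramification is connected. The obstruction can be nonzero: the local-global principle for the index, and the Hasse--Minkowski principle in dimensions $5$ and $6$, fail over fields $\mathbf F_q(x,y)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to compute the index of a Brauer class over the function field of a surface over a finite field, and to decide whether it can be read off from the completions of that field. We treat all periods prime to the characteristic (Theorem \ref{T:index}). For prime period the answer takes the following form. Fix a finite field $k$ and a prime $\ell$ different from its characteristic.

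\begin{theorem}
\leavevmode
\begin{enumerate}
\item Let $F$ be the function field of a surface over $k$ and let $\alpha\in\Br(F)$ be a ramified class of period $\ell$. Let $X$ be an admissible model of $F$, and suppose that the ramification divisor $D\subset X$ has $r$ connected components. Assume that $\alpha$ has index $\ell$ over the completion of $F$ at each irreducible component of $D$. There is a class
$$o(\alpha)\in\coker\bigl(\Pic(X)\to(\Z/\ell)^{r-1}\bigr),$$
defined by class field theory on $D$, such that $\ind(\alpha)=\ell$ if and only if $o(\alpha)=0$. In particular, $\ind(\alpha)=\ell$ if $D$ is connected.
\item Suppose that $|k|\equiv1\pmod{\ell^2}$. Let $\zeta\in k^\times$ have order $\ell$, let $u\in k^\times$ not be an $\ell$th power, and put
$$f=(x+y)^\ell+(y+1)^\ell+(1+\zeta x)^\ell-x^\ell-y^\ell-1.$$
Then $(x,y)_\ell\otimes(u,f)_\ell$ is a division algebra over $k(x,y)$, but its index divides $\ell$ over the Henselization at every non-trivial valuation.
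\item Suppose that $|k|\equiv1\pmod 4$. Let $u\in k^\times$ be a non-square and put $g=x^2+y^2+1-2xy-2x-2y$. The quadratic forms
$$\langle y,\,xy,\,u,\,g,\,ug\rangle\qquad\text{and}\qquad\langle x,\,y,\,xy,\,u,\,g,\,ug\rangle$$
are anisotropic over $k(x,y)$ and isotropic over the Henselization at every non-trivial valuation.
\end{enumerate}
\end{theorem}

A smooth projective model $X$ is \emph{admissible} if $D$ has simple normal crossings and $\alpha$ does not split over the Henselization of $X$ at any singular point of $D$. Such models always exist. The residues of $\alpha$ define cyclic covers of the components of $D$. If $\Gamma_1,\dots,\Gamma_r$ are the connected components of $D$, the $j$th coordinate of the map in (1) sends a curve $C$ transverse to $D$ to the sum of the Frobenius elements of these covers at the points of $C\cap\Gamma_j$.

Over an algebraically closed field, period and index agree by de Jong's theorem \cite{dJ}. Over a finite field, Lieblich proved that they agree for unramified classes \cite{L-pi} and that in general the index divides the square of the period \cite{L-trdeg}. Thus the index in (1) is $\ell$ or $\ell^2$, and the problem is to tell which. For function fields of $p$-adic curves the same problem has a purely local answer, due to Saltman \cite{Sal}; see also Reddy and Suresh \cite{RS}. Over those fields the Hasse--Minkowski principle holds in dimension at least $3$ when $p$ is odd \cite{CTPS}. Parts (1) and (2) show how much of Saltman's criterion survives over finite fields. Auel and Suresh \cite{AS} gave counterexamples to the Hasse--Minkowski principle over algebraically closed constant fields. We know of no earlier ones in dimension $5$ or $6$ for surfaces over finite fields. The closest analogue of (1) is Benoist's theorem on real surfaces \cite{Ben}, where the Picard group also decides whether period equals index.

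The proof uses several existing techniques. Absorbing the ramification in a root stack, and studying twisted sheaves through their restriction to its boundary, are methods of Lieblich \cite{L-arith,L-trdeg}. The comparison of two bundles through determinantal curves comes from the theory of asymptotic irreducibility \cite{OG}, \cite[Chapter 9]{HL}. The observation that merging components by elementary modifications yields a Galois-stable component is due to de Jong and Starr; it is carried out for twisted sheaves in \cite{L-orb}.

Three further points are needed to reach the exact index. First, over $\ol k$ every twisted bundle on the boundary extends to the surface as soon as its determinant does (Proposition \ref{P:extend}). Second, modifications at stacky points allow the determinant condition to be relaxed along one component, which is why $r-1$ appears in place of $r$. Third, the determinants of $k$-rational boundary bundles form a single coset, cut out by Artin symbols (Proposition \ref{P:coset}).

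We do not assume that $\Br(X)$ is finite, in contrast with the local-global results of \cite{SS}, which depend on the Tate conjecture. Classes whose period is divisible by the characteristic are not treated.

\section{Notation}

Let $X$ be a smooth projective geometrically connected surface over the finite field $k$, with function field $F$ and ample sheaf $\ms O(1)$. A bar denotes base change to $\ol k$, and $\sigma$ is the Frobenius automorphism of $\ol k$ over $k$.

Fix $n\geq2$ invertible in $k$ and $\alpha\in\Br(F)$ with $n\alpha=0$. We assume that $\alpha$ is unramified on $U=X\setminus D$, where $D=\sum D_i$ is a normal crossings divisor with smooth irreducible components. The singular points of $D$ are called \emph{corners}, and $D_i^\circ$ is the complement of the corners in $D_i$. We write $\chi_i\in\H^1(D_i^\circ,\Z/n)$ for the residue of $\alpha$.

Let $\pi:\ms X\to X$ be the fiber product of the stacks of $n$th roots of the $D_i$. It is a smooth tame Deligne--Mumford stack with tautological divisors $\ms D_i$, and we put $\ms D=\sum\ms D_i$. The functor $\pi_\ast$ is exact. An invertible sheaf on $\ms X$ or $\ms D$ on which the stabilizers act trivially descends uniquely to $X$ or $D$, and we identify the two sheaves.

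\section{Preliminaries on root stacks and twisted sheaves}

\subsection{Extending the class}

\begin{lem}[{cf.\ \cite{L-arith}}]\label{L:gerbe}
There is a $\m_n$-gerbe $\ms G\to\ms X$ whose Brauer class at the generic point is $\alpha$.
\end{lem}
\begin{proof}
Lift $\alpha$ to $\H^2(U,\m_n)$. The residue of the lift along $\ms D_i$ is the pullback of $n\chi_i=0$, so the class extends to the complement of the corners in $\ms X$. It extends across the corners by cohomological purity.
\end{proof}

Fix such a gerbe. A \emph{twisted sheaf} on a stack over $\ms X$ is a coherent sheaf on the pullback of $\ms G$ on which $\m_n$ acts by the standard character. A \emph{twisted bundle} is a locally free one. The index of $\alpha$ divides $m$ if and only if $\ms X$ carries a twisted sheaf of rank $m$ \cite{L-pi}; the double dual of such a sheaf is a twisted bundle. The determinant of a twisted sheaf of rank $n$ is untwisted. By a \emph{simple} sheaf we mean a twisted sheaf of length one on $\ol{\ms X}$.

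\subsection{Types}\label{S:types}

For $z\in D(\ol k)$ let $G_z$ be the stabilizer of the point of $\ol{\ms G}$ over $z$. We consider only those representations of $G_z$ on which the central $\m_n$ acts by the standard character. The irreducible ones are the simple sheaves at $z$. The \emph{type} of a twisted bundle at $z$ is its fiber, as a representation of $G_z$.

If $z\in D_i^\circ(\ol k)$, then $G_z$ is a central extension of a cyclic group, hence commutative. Its $n$ irreducible representations form a $\Z/n$-torsor under tensor product with $\ms O(\ms D_i)$. As $z$ varies we obtain a $\Z/n$-torsor
$$\widetilde D_i\to D_i^\circ,$$
whose class is $\chi_i$ up to a universal sign (cf.\ \cite{L-arith}). Indeed, if $t$ is a local equation of $D_i$, then over the Henselization at its generic point $\alpha$ is the sum of an unramified class and $(\chi_i,t)$. The latter extends to the root stack as the cup product of $\chi_i$ with the $\m_n$-torsor $t^{1/n}$.

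The multiplicity of a character in a twisted bundle is locally constant on $\widetilde D_i$. We call these multiplicities the \emph{generic type} of the bundle. They also make sense for a torsion free twisted sheaf on $\ol{\ms X}$, and they are locally constant in flat families.

Now let $z$ be a corner, say on $D_1\cap D_2$. Then $G_z$ is a central extension of $\m_n\times\m_n$. The preimages $G_1,G_2$ of the two factors are the specializations of the stabilizers along the two branches. Two bundles therefore have the same generic type along the $i$th branch if and only if their types at $z$ agree on $G_i$. Let $d$ be the order of the commutator pairing of $G_z$. The local monodromy of $\widetilde D_1$ at $z$ is the conjugation action of $G_2$ on the characters of $G_1$, and symmetrically. So both covers have ramification index $d$ at $z$.

\begin{lem}\label{L:corner}
Put $s=n/d$. The irreducible representations of $G_z$ have dimension $d$ and form a $(\Z/s)^2$-torsor under tensor product with $\ms O(\ms D_1)$ and $\ms O(\ms D_2)$. A virtual representation whose restrictions to $G_1$ and $G_2$ vanish is an integral combination of derived fibers of simple sheaves at $z$.
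\end{lem}
\begin{proof}
The first statement is the usual description of the projective representations of a finite abelian group. The virtual representations thus form a free module of rank one over $\Z[t_1,t_2]/(t_1^s-1,t_2^s-1)$. An irreducible representation restricts to $G_i$ as the sum of one orbit of $s\Z/n\Z$ on the characters. So the kernels of the two restrictions are the multiples of $1-t_2$ and of $1-t_1$. Their intersection consists of the multiples of $(1-t_1^{-1})(1-t_2^{-1})$. By the Koszul resolution, the derived fiber of the simple sheaf $\rho$ is $(1-t_1^{-1})(1-t_2^{-1})\rho$.
\end{proof}

Tensoring any nonzero twisted bundle with a sum of sheaves $\ms O(\sum a_i\ms D_i)$, we obtain a twisted bundle $V$ on $\ms X$, defined over $k$, whose type at each point contains every irreducible representation. Every twisted sheaf is then a quotient of a sum of copies of some $V(-m)$, and so has a finite resolution by twisted bundles. We fix $V$ and write
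$$e(M)=\sum(-1)^i\dim\Ext^i(V,M).$$
This number is additive, locally constant in flat families, and invariant under $\sigma$.

\subsection{General maps}

If two twisted bundles of rank $n$ have the same types, the determinant of a map between them is a section of an invertible sheaf on the coarse space.

\begin{defn}
Such a map on $\ol{\ms D}$ is \emph{transverse} if the zero scheme of its determinant in $\ol D$ is finite, reduced and disjoint from the corners. Such a map on $\ol{\ms X}$ is \emph{transverse} if its restriction to $\ol{\ms D}$ is transverse and its determinant defines a smooth connected curve $C\subset\ol X$.
\end{defn}

In the second case $C$ meets $\ol D$ transversally, so $\ms C=C\times_X\ms X$ is a smooth stacky curve. The cokernel of the map is an invertible twisted sheaf on $\ms C$.

\begin{lem}\label{L:bertini}
Let $m$ be sufficiently large.
\begin{enumerate}
\item If $E,E'$ are twisted bundles of rank $n$ on $\ol{\ms D}$ with the same types, a general map $E(-m)\to E'$ is transverse, and is an isomorphism on a given finite set.
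\item If $A,A'$ are twisted bundles of rank $n$ on $\ol{\ms X}$ with the same types, every transverse map $A(-m)|_{\ol{\ms D}}\to A'|_{\ol{\ms D}}$ extends to a transverse map $A(-m)\to A'$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\pi_\ast$ is exact, Serre's theorems apply to the sheaves of homomorphisms. In (1), global maps therefore surject onto the fibers along any given finite set and onto the first order jets at each point of $\ol D_i^\circ$. Near such a point a map is a block diagonal matrix with square blocks. The jets whose determinant vanishes to order two have codimension at least $2$: either the constant term has corank at least two, or it has corank one and the linear term satisfies a nonzero linear equation. As $\dim D=1$, a general map has no such jet.

In (2), the extensions form a nonempty affine space under $\Hom(A(-m),A'(-\ol{\ms D}))$. This space surjects onto the first order jets at each point of $\ol U$. There the jets whose determinant vanishes to order two have codimension at least $3$, so the determinant curve of a general extension is smooth on $\ol U$. It is smooth along $\ol D$ because its intersection with $\ol D$ is reduced, and it is connected because it is ample.
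\end{proof}

\section{Twisted bundles with prescribed boundary values}

\subsection{Prescribing the types}

\begin{lem}\label{L:types}
For every twisted bundle $E$ of rank $n$ on $\ol{\ms D}$ there is a twisted bundle $M$ of rank $n$ on $\ol{\ms X}$ with the same types.
\end{lem}
\begin{proof}
By de Jong's theorem \cite{dJ}, the index of $\alpha$ over $\ol k(X)$ divides $n$. So there is a twisted bundle $M$ of rank $n$ on $\ol{\ms X}$. At a generic point of $\ol D$, the bundle $E$ lifts to the completion of $\ol{\ms X}$. Over the fraction field this lift is isomorphic to $M$, since both have rank $n$. Changing the lattice of $M$ at these generic points, we may assume that $M$ and $E$ have the same generic types.

By Lemma \ref{L:corner}, we can add to the class of $M$ in the Grothendieck group a combination of simple sheaves at the corners so that its derived fiber at each $z\in D(\ol k)$ is the class of $E_z$. Write the resulting class as $[V_2]-[V_1]$ with $V_1,V_2$ twisted bundles. Then $V_{2,z}\cong V_{1,z}\oplus E_z$ for all $z$. For large $m$, a general map $V_1(-m)\to V_2$ is injective, and is injective on the fibers at the corners and at a chosen point of each component of $\ol D$. The double dual of its cokernel has the types of $E$ at these points, hence everywhere.
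\end{proof}

\subsection{Prescribing the restriction}

\begin{prop}\label{P:extend}
Let $E$ be a twisted bundle of rank $n$ on $\ol{\ms D}$, let $L\in\Pic(\ol{\ms X})$, and fix an isomorphism $\det E\cong L|_{\ol{\ms D}}$. There is a twisted bundle $M$ of rank $n$ on $\ol{\ms X}$ with isomorphisms $M|_{\ol{\ms D}}\cong E$ and $\det M\cong L$ compatible with the given one.
\end{prop}
\begin{proof}
Take $M_0$ as in Lemma \ref{L:types}. Then $\det M_0=L\otimes N$ with $N\in\Pic(\ol X)$. For large $m$ choose a transverse map $\psi:E(-m)\to M_0|_{\ol{\ms D}}$. Its cokernel is a sum of simple sheaves, one at each point of the zero scheme $Z$ of $\det\psi$. By the dimension count used in Lemma \ref{L:bertini}, the section $\det\psi$ extends to a section $h$ of $N(nm)$ defining a smooth curve $C$. Let $\ms C=C\times_X\ms X$.

By Tsen's theorem there is an invertible twisted sheaf $\ms L_0$ on $\ms C$. Twisting by multiples of the stacky points, we may identify $\ms L_0|_{\ol{\ms D}}$ with $\coker\psi$. After a further twist by a sufficiently ample sheaf on $C$, the surjection $M_0\to\coker\psi$ lifts to a map $M_0\to\ms L_0$. Let $\ms L$ be its image and $M_1$ its kernel.

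The sheaf $\ms L$ is invertible on $\ms C$ and equals $\ms L_0$ near $Z$, so $M_1$ is locally free. The sequence $0\to M_1\to M_0\to\ms L\to0$ stays exact on $\ol{\ms D}$, whence $\psi$ identifies $E(-m)$ with $M_1|_{\ol{\ms D}}$. The map $\det M_1\to\det M_0$ has divisor $C$, so there is a unique isomorphism $\det M_1\cong L(-nm)$ which turns it into multiplication by $h$. The two isomorphisms are compatible because $h|_{\ol D}=\det\psi$. Take $M=M_1(m)$.
\end{proof}

\section{Components of moduli and the index}

Fix $L\in\Pic(\ms X)$. Let $\mf M$ be the stack of torsion free twisted sheaves $M$ of rank $n$ with an isomorphism $\det M\cong L$. It is an algebraic stack locally of finite type over $k$ \cite{L-coh}. No stability condition is imposed. We write $[M]$ for the connected component of $\ol{\mf M}$ containing $M$.

\subsection{Modifications}

Let $Y$ be either $\ol U$ or a connected component of some $\widetilde D_i\otimes\ol k$. Its points $y$ parametrize simple sheaves $S_y$. In the second case, we consider only components $[M]$ whose generic type is positive on $Y$. In both cases $\Hom(M,S_y)\neq0$ for all $y\in Y$.

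The triples consisting of a sheaf $M'$ in $[M]$, a point $y\in Y$, and a nonzero map $M'\to S_y$ up to scalars form a stack which is proper and surjective over $[M]\times Y$, with projective spaces as fibers. This stack is therefore connected. The kernels of the maps form a flat family, so they lie in a single component, which we denote by $T_Y[M]$. We abbreviate $T_{\ol U}$ to $T$. These operators commute, as one sees by modifying at distinct points, and $\sigma T_Y=T_{\sigma Y}\sigma$.

\begin{lem}\label{L:relation}
On the components whose generic type is positive on all of $\widetilde D_1\otimes\ol k$, the operator $T$ is a product of operators $T_Y$ with $Y\subset\widetilde D_1\otimes\ol k$.
\end{lem}
\begin{proof}
Fix a component of $\ol D_1^\circ$. Given $M$, choose a point $z$ on it where $M$ is locally free and a smooth curve $C$ through $z$ transverse to $\ol D$. Choose an invertible twisted sheaf $\ms L$ on $\ms C$ and a map $M\to\ms L$ which is surjective at $z$. For $c\in C$ near $z$, the kernels of $M\to\ms L/\ms L(-c)$ form a flat family. For $c\neq z$ the quotient is a simple sheaf on $\ol U$. For $c=z$ its composition factors are the $n$ simple sheaves at $z$.
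\end{proof}

\begin{prop}\label{P:connect}
Let $M_1,M_2$ be twisted bundles in $\ol{\mf M}$. Let $\phi_i:W\to M_i$ be transverse maps whose determinants $h_1,h_2$ agree on $\ol D$, where they have zero scheme $Z$. Let $\ms L_i\subset\coker\phi_i$ be nonzero subsheaves with the same types at the points of $Z$, and let $M_i'\subset M_i$ be their preimages. Then $T^{a_1}[M_1']=T^{a_2}[M_2']$ for some $a_1,a_2\geq0$.
\end{prop}
\begin{proof}
Let $C_t$ be the curve defined by $(1-t)h_1+th_2$, and let $S\subset\mathbf A^1$ be the open set where it is smooth. Each $C_t$ with $t\in S$ is connected and meets $\ol D$ transversally in $Z$. Let $\mf P_b\to S$ be the stack of invertible twisted sheaves $\ms L$ on the curves $\ms C_t$ which have the given types at $Z$ and satisfy $e(\ms L)=b$. It is smooth over $S$. Two sheaves on $\ms C_t$ with the same types differ by an invertible sheaf on $C_t$, and a twist of degree one changes $e$ by $\rk V$. Hence the nonempty fibers of $\mf P_b\to S$ are irreducible, and $\mf P_b$ is irreducible or empty.

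The images in $S$ of two nonempty $\mf P_b$ meet, so $e(\ms L_1)\equiv e(\ms L_2)$ modulo $\rk V$. We can therefore choose effective divisors $A_i$ on the two curves, disjoint from $Z$ and of large degrees $a_i$, such that the sheaves $\ms L_i(-A_i)$ lie in the same $\mf P_b$. They lie in the open substack on which $\H^1(\ms C_t,\ms L^\vee\otimes W(C_t))=0$. Over this substack the spaces
$$\Ext^1(\ms L,W)=\H^0(\ms C_t,\ms L^\vee\otimes W(C_t))$$
form a vector bundle. The extensions with torsion free middle term are open in it, so they form an irreducible family of sheaves of determinant $\det W\otimes\ms O(C_t)\cong L$. This family contains the preimage of $\ms L_i(-A_i)$ in $M_i$, which lies in $T^{a_i}[M_i']$, for $i=1,2$.
\end{proof}

\subsection{Descent}

The next proposition is a form of the argument of de Jong and Starr used in \cite{L-orb}.

\begin{prop}\label{P:descent}
If some connected component of $\ol{\mf M}$ is stable under $\sigma$, then $\ind(\alpha)$ divides $n$.
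\end{prop}
\begin{proof}
Call $M$ \emph{good} if the traceless parts $\Hom(M,M)_0$ and $\Ext^2(M,M)_0$ vanish. Since $n$ is invertible, the second space contains the obstructions to deforming $M$ with fixed determinant, and it is dual to $\Hom(M,M\otimes\omega_{\ms X})_0$ by Serre duality \cite{Nir}; see \cite{L-orb}. The good locus $\mf M^\circ$ is thus open and smooth, and it is a $\m_n$-gerbe over an algebraic space.

Let $Q_a(M)$ be the irreducible variety parametrizing the kernels of surjections from $M$ to simple sheaves at $a$ distinct points of $\ol U$ where $M$ is locally free. For large $a$ its general member is good. Indeed, let $K$ be $\ms O$ or $\omega_{\ms X}$. For $M'\in Q_1(M)$ we have $\Hom(M',M'\otimes K)_0\subset\Hom(M,M\otimes K)_0$. A nonzero traceless map is not scalar at a general point, so it does not preserve a general $M'$. The dimension therefore drops at each step until it is zero.

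Suppose that $[M]=[\sigma M]$. Then $M$ and $\sigma M$ are joined by a finite chain of irreducible substacks of $\ol{\mf M}$. Over each of these, the varieties $Q_a$ form a smooth family with irreducible fibers, so its total space is irreducible. For large $a$, the good loci of consecutive total spaces meet, and the first and last meet $Q_a(M)$ and $Q_a(\sigma M)$. Hence the good members of $Q_a(M)$ and of $Q_a(\sigma M)=\sigma Q_a(M)$ lie in the same connected component of $\ol{\mf M}^\circ$. This component is irreducible and stable under $\sigma$.

The coarse space of $\mf M^\circ$ therefore contains a geometrically irreducible $k$-variety. By the Lang--Weil estimates, it has a point over the extension $k_j$ of degree $j$ for every large $j$. This point lifts to $\mf M^\circ$ because $\H^2(k_j,\m_n)=0$. Pushing the corresponding sheaf forward to $\ms X$, we see that $\ind(\alpha)$ divides $nj$ for all large $j$.
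\end{proof}

\subsection{The index}

\begin{thm}\label{T:index}
\leavevmode
\begin{enumerate}
\item The index of $\alpha$ divides $n$ if and only if there is a twisted bundle $E$ of rank $n$ on the curve $\ms D$ whose determinant lies in the image of $\Pic(\ms X)\to\Pic(\ms D)$.
\item Suppose that $\chi_1$ has order $n$. Then the index already divides $n$ if there is a twisted bundle $E$ of rank $n$ on $\ms D$ with $\det E\cong L|_{\ms D}(-B)$, where $L\in\Pic(\ms X)$ and $B$ is a finite set of closed points of $D_1^\circ$.
\end{enumerate}
\end{thm}

All sheaves in the statement are defined over $k$. Twisting $E$ changes its determinant by an $n$th power, so the condition in (1) concerns only the finite group $\Pic(\ms D)/n$. Letting $n$ vary, we obtain the index of any class of period prime to the characteristic.

\begin{proof}
If the index divides $n$, restrict a twisted bundle of rank $n$ from $\ms X$ to $\ms D$. We prove the converse together with (2), taking $B=\emptyset$ in case (1).

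Choose a twisted bundle $E'\supset\ol E$ such that $E'/\ol E$ consists of one simple sheaf at each point of $\ol B$. Then $\det E'\cong L|_{\ol{\ms D}}$. By Proposition \ref{P:extend}, $E'$ extends to a twisted bundle $M$ of determinant $L$. Put $M_1=M$ and $M_2=\sigma M$. The inclusion $\ol E\subset E'$ and its conjugate give maps $j_i:\ol E\to M_i|_{\ol{\ms D}}$ which are isomorphisms away from $\ol B$. Both have the same determinant, namely the given $k$-rational map $\det E\to L|_{\ms D}$.

Let $W=M(-m)$ with $m$ large. By Lemma \ref{L:bertini}, there is a transverse map $\psi:W|_{\ol{\ms D}}\to\ol E$ which is an isomorphism along $\ol B$, and the maps $j_i\psi$ extend to transverse maps $\phi_i:W\to M_i$. Their determinants agree on $\ol D$. Their cokernels have the same types at the zeros of $\det\psi$, so the types can differ only on $\ol B$.

If $B=\emptyset$, Proposition \ref{P:connect} gives $T^{a_1}[M]=T^{a_2}[\sigma M]$. Each application of $T$ lowers $e$ by $\rk V$, so $a_1=a_2$. Thus $T^{a_1}[M]$ is stable under $\sigma$, and Proposition \ref{P:descent} proves (1).

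In case (2) the cover $\widetilde D_1$ is connected. So $\sigma$ permutes the set $I$ of its geometric components transitively, and the generic types of $E$ and $V$ are positive constants on it. For $\lambda\in\N^I$ write $T^\lambda=\prod T_Y^{\lambda(Y)}$. Twisting $\coker\phi_2$ down by multiples of the stacky points over $\ol B$ gives a subsheaf with the types of $\coker\phi_1$. The quotient is an extension of simple sheaves on $\ol D_1^\circ$. By Proposition \ref{P:connect} and Lemma \ref{L:relation},
$$T^\lambda[M]=T^\mu[\sigma M]\qquad\text{for some }\lambda,\mu\in\N^I.$$
Each $T_Y$ lowers $e$ by $(\rk V)/n$, so the coordinates of $\lambda-\mu$ sum to zero. Hence $\lambda-\mu=\nu-\sigma\nu$ for some $\nu\in\Z^I$. Adding a large constant to $\nu$, we may assume that $\sigma\nu\geq\mu$. Then
$$\sigma\bigl(T^\nu[M]\bigr)=T^{\sigma\nu-\mu}\,T^\mu[\sigma M]=T^{\sigma\nu-\mu+\lambda}[M]=T^\nu[M],$$
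and Proposition \ref{P:descent} applies again.
\end{proof}

\section{Classes of prime period}

From now on $n=\ell$ is prime and $D$ is exactly the ramification divisor, so every $\widetilde D_i$ is connected. If both residue covers split at a corner $P$, then $\alpha$ is unramified, hence trivial, over the Henselization of $X$ at $P$. Blowing up $P$ then removes the corner and adds no component to $D$. This shows that admissible models exist. We assume that $X$ is admissible, and write $\Gamma_1,\dots,\Gamma_r$ for the connected components of $D$.

\subsection{The reciprocity obstruction}

A corner $P\in D_1\cap D_2$ is of one of two kinds (cf.\ \cite{Sal}). At a \emph{ramified} corner both covers ramify, and by Lemma \ref{L:corner} there is a single irreducible representation, of dimension $\ell$. At an \emph{unramified} corner the irreducible representations form a $(\Z/\ell)^2$-torsor of characters. The Frobenius element of $k(P)$ acts on it by a translation $(u_1,u_2)$, which up to sign is $(\chi_1(P),\chi_2(P))$. This vector is nonzero by admissibility. We write $\ms P$ for the reduced point of $\ms X$ over $P$; it is a divisor on both $\ms D_1$ and $\ms D_2$.

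\begin{lem}\label{L:local}
Suppose that $\alpha$ has index $\ell$ over the completion of $F$ at each $D_i$. Then $\ms D$ carries a twisted bundle of rank $\ell$. At an unramified corner, both $u_1$ and $u_2$ are nonzero, and the type of any such bundle is a single Frobenius orbit.
\end{lem}
\begin{proof}
A lattice in a twisted sheaf of rank $\ell$ over the completion restricts to the generic point of $\ms D_i$, and extends to a twisted bundle $E_i$ of rank $\ell$ on $\ms D_i$. Since $\widetilde D_i$ is connected, its generic type is constantly one. To glue the $E_i$, it suffices to match their types at the corners, because twisted sheaves on $\ms P$ which are geometrically isomorphic are isomorphic.

At a ramified corner the types agree automatically. At an unramified corner the type of $E_1$ is a Frobenius-stable set of $\ell$ characters with distinct restrictions to $G_1$. It is therefore a single orbit, and $u_1\neq0$. The same holds for $E_2$ and $u_2$. Replacing $E_1$ by $E_1(\ms P)$ translates its orbit by $(0,1)$ and changes no other type. Since $u_1\neq0$, these translations reach every orbit.
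\end{proof}

Keep the hypothesis of the lemma. The group $\Pic(D)$ is the quotient of the product of the id\`ele class groups of the fields $k(D_i)$ by the units of the complete local rings of $D$. Let $\mathcal N\subset\Pic(D)$ be the image of the norms of id\`eles from the fields $k(\widetilde D_i)$. By class field theory, the characters $\chi_i$ identify $\Pic(D)/\mathcal N$ with the quotient of $\bigoplus_i(\Z/\ell)\mathbf b_i$ by the images of the local units.

These images vanish except at the ramified corners. At a ramified corner on $D_1\cap D_2$, the residues of $\chi_1$ and $\chi_2$ are nonzero and opposite \cite[\S1]{Kato}, and a unit has the same value on both branches. So the units there generate $\mathbf b_1-\mathbf b_2$. Summing the coordinates over each $\Gamma_j$ therefore defines a homomorphism
$$\theta=(\theta_1,\dots,\theta_r):\Pic(D)\to(\Z/\ell)^r.$$

\begin{prop}\label{P:coset}
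The determinants of the twisted bundles of rank $\ell$ on $\ms D$ form a single coset of $\ker\theta$ in $\Pic(\ms D)$.
\end{prop}
\begin{proof}
We describe two operations on such a bundle $E$. At the generic point of $\ms D_i$ its endomorphism ring is $k(\widetilde D_i)$, and the determinant of an endomorphism is its norm. The first operation reglues the completions of $E$ to its generic fibers by an id\`ele of these fields. It changes $\det E$ by an arbitrary element of $\mathcal N$.

For the second, let $P$ be an unramified corner and choose $j$ with $u_1+ju_2=0$. The vectors $(0,1)$ and $(j,0)$ are congruent modulo $(u_1,u_2)$, so $E|_{\ms D_1}(\ms P)$ and $E|_{\ms D_2}(j\ms P)$ have the same type at $P$. Glue them there, leaving $E$ unchanged away from $P$. The determinant changes by an id\`ele at $P$ with valuations $(1,j)$. Up to sign, its class modulo $\mathcal N$ is $u_1\mathbf b_1+ju_2\mathbf b_2=u_1(\mathbf b_1-\mathbf b_2)$.

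Together with $\mathcal N$, these classes generate $\ker\theta$. So every element of the coset of $\det E$ occurs. Conversely, let $E'$ be another twisted bundle of rank $\ell$. The second operation reaches every possible type at $P$, so we may assume that $E$ and $E'$ have the same types. They are then isomorphic at the generic points and over the completion at each closed point. Hence they differ by an operation of the first kind.
\end{proof}

\begin{defn}
Choose a twisted bundle $E_0$ of rank $\ell$ on $\ms D$, and $L_0\in\Pic(\ms X)$ on which the stabilizers act as they do on $\det E_0$; some $\ms O(\sum a_i\ms D_i)$ will do. We define $o(\alpha)$ to be the class of
$$(\theta_1,\dots,\theta_{r-1})\bigl(\det E_0\otimes L_0^{-1}|_{\ms D}\bigr)$$
in the cokernel of $(\theta_1,\dots,\theta_{r-1}):\Pic(X)\to(\Z/\ell)^{r-1}$. For unramified $\alpha$ we put $o(\alpha)=0$.
\end{defn}

This class is independent of $E_0$ by Proposition \ref{P:coset}. It is independent of $L_0$ because two choices differ by an element of $\Pic(X)$. A change of the gerbe $\ms G$ multiplies all determinants by a fixed element of $\Pic(\ms X)$, so it has no effect either.

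\begin{proof}[Proof of part (1) of the Theorem]
We may replace $k$ by its algebraic closure in $F$. If $\ind(\alpha)=\ell$, take $E_0=M|_{\ms D}$ and $L_0=\det M$ for a twisted bundle $M$ of rank $\ell$ on $\ms X$. This gives $o(\alpha)=0$.

Conversely, suppose that $o(\alpha)=0$. We can choose $L_0$ so that $\theta_1,\dots,\theta_{r-1}$ vanish on $N=\det E_0\otimes L_0^{-1}|_{\ms D}$. Number the components so that $D_1\subset\Gamma_r$. By the Chebotarev density theorem there is a closed point $B\in D_1^\circ$ with $\theta_r(B)=-\theta_r(N)$. Then $N(B)\in\ker\theta$, so Proposition \ref{P:coset} provides $E$ with $\det E\cong L_0|_{\ms D}(-B)$. Now apply Theorem \ref{T:index}(2).
\end{proof}

\subsection{Failure of the local-global principle}

\begin{proof}[Proof of part (2) of the Theorem]
Put $\beta=(x,y)_\ell$, $\gamma=(u,f)_\ell$ and $\alpha=\beta+\gamma$. The homogenization $G(x,y,z)$ of $f$ restricts to the sides of the coordinate triangle in $\PP^2$ as
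\begin{equation}\label{E:sides}
G(x,y,0)=(x+y)^\ell,\qquad G(0,y,z)=(y+z)^\ell,\qquad G(x,0,z)=(z+\zeta x)^\ell.
\end{equation}
The curve $G=0$ thus meets the triangle only at $(1:-1:0)$, $(0:1:-1)$ and $(1:0:-\zeta)$. Both $-1$ and $\zeta$ are $\ell$th powers in $k$. So $-y/x$, $y$ and $x$, respectively, are $\ell$th powers in the Henselizations at these three points. As $\beta=(x,-y/x)_\ell$, it splits over all three. Being unramified elsewhere on the curve $G=0$, it splits over the Henselization at every closed point of that curve.

\emph{The local indices.} Let $c\in\PP^2$ be the center of a non-trivial valuation. It is enough to bound the index over the Henselization of $\PP^2$ at $c$. If $c$ lies on $G=0$, then $\beta$ splits there. We have seen this for closed points, and at a generic point of the curve it follows from the Albert--Brauer--Hasse--Noether theorem. If $c$ lies on the triangle but not on $G=0$, then $f$ becomes an $\ell$th power by \eqref{E:sides}, and $\gamma$ splits. Otherwise $\alpha$ is unramified at $c$. The residue field is then finite or global, so the local index equals the local period. In all cases it divides $\ell$.

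\emph{The model.} At each of the three points there are local coordinates $(v,w)$ in which the side is $v=0$ and the curve has equation $w^\ell+vh$. Blow up the point on the side $\ell$ times in succession. Then $v=v'w^\ell$, and near the strict transform of the side the equation becomes $w^\ell(1+v'h)$. After further blowing up away from the triangle we obtain an admissible model $X$.

Let $\Gamma\subset X$ be the strict transform of the triangle, and let $Z$ be the part of $\operatorname{div}(f)$ whose multiplicities are prime to $\ell$. Then $Z$ is disjoint from $\Gamma$, and its class lies in $\ell\Pic(X)$. The class $\beta$ ramifies exactly along $\Gamma$. The class $\gamma$ ramifies along the union $Q$ of those components of $Z$ whose constant field has degree prime to $\ell$ over $k$. So $D=Q\sqcup\Gamma$. We take $\Gamma_r=\Gamma$ and put $\theta'=\theta_1+\dots+\theta_{r-1}$.

The residue of $\gamma$ along a component $C$ of $Q$ is $\operatorname{ord}_C(f)$ times a fixed generator of $\H^1(k,\Z/\ell)$. Hence, up to a fixed unit of $\Z/\ell$,
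$$\theta'(N)=\sum_{C\subset Q}\operatorname{ord}_C(f)\deg_k(N|_C).$$
A class defined over $k$ has degree divisible by $\ell$ on each remaining component of $Z$. For $N\in\Pic(X)$ the sum is therefore $N\cdot Z$, which vanishes modulo $\ell$. So $\theta'$ can be evaluated on $o(\alpha)$, and it suffices to show that the value is nonzero.

\emph{The obstruction.} Apply Lemma \ref{L:gerbe} to $\beta$ on the root stack along $\Gamma$, and let $\xi\in\H^2(X\setminus\Gamma,\m_\ell)$ be the class of the resulting gerbe. Take $\ms G$ to be the sum of this gerbe and a gerbe for $\gamma$ on $\ms X$. Since $\gamma$ is a symbol, there is a $\gamma$-twisted bundle $W$ of rank $\ell$ on $\ms X$. Since the Brauer group of a proper curve over a finite field vanishes, there is an invertible $\xi$-twisted sheaf $N$ on $Q$. We may take $E_0=W\otimes N$ over $Q$, and $L_0$ equal to $\det W$ away from $\Gamma$. Over $Q$ we then have $\det E_0\otimes L_0^{-1}=N^{\otimes\ell}$, whose Kummer class is $\pm\xi|_Q$. Up to a unit, $\theta'(o(\alpha))$ is thus the degree $\xi\cdot\ol Z\in\Z/\ell$.

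This degree is a linking number. The root $f^{1/\ell}$ defines a $\m_\ell$-torsor on the complement of $\ol Z$; let $\tau\in\H^1(\ol\Gamma,\m_\ell)$ be its restriction. The class of $\ol Z$ with compact supports is $\pm\delta\tau$, where
$$\delta:\H^1(\ol\Gamma,\m_\ell)\to\H^2_c(\ol X\setminus\ol\Gamma,\m_\ell)$$
is the boundary map. Under Poincar\'e duality $\delta$ is adjoint to
$$\partial:\H^2(\ol X\setminus\ol\Gamma,\m_\ell)\to\H^3_{\ol\Gamma}(\ol X,\m_\ell)=\H^1(\ol\Gamma,\m_\ell)^\vee,$$
so $\xi\cdot\ol Z=\pm\langle\partial\xi,\tau\rangle$. As $\ol\Gamma$ is a cycle of rational curves, $\H^1(\ol\Gamma,\m_\ell)$ has order $\ell$. We have $\partial\xi\neq0$ because $\beta$ remains ramified over $\ol k$. Finally, the three roots $x+y$, $y+z$ and $z+\zeta x$ in \eqref{E:sides} agree at two vertices of the triangle and differ by $\zeta$ at the third, so $\tau\neq0$.

Therefore $o(\alpha)\neq0$. By part (1) the index of $\alpha$ is not $\ell$, so it is $\ell^2$.
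\end{proof}

\subsection{Quadratic forms}

\begin{proof}[Proof of part (3) of the Theorem]
Take $\ell=2$ in part (2) and replace $y$ by $-y$. Since $-1$ is a square, we find that $(x,y)_2\otimes(u,g)_2$ is a division algebra. By Albert's theorem \cite[III.4.8]{Lam}, its Albert form $\langle x,y,xy,u,g,ug\rangle$ is anisotropic. It remains to show that the subform $q=\langle y,xy,u,g,ug\rangle$ is isotropic over the Henselization of $\PP^2$ at each point $c$ other than the generic point.

The conic $g=0$ is parametrized isomorphically by $(s^2:t^2:(s+t)^2)$. If $c$ lies on it, one of $x$, $y$, $xy$ therefore becomes a square. In the first case $\langle y,xy\rangle$ is isotropic. In the other two, $q$ contains $\langle1,x,g\rangle$, which is isotropic because $g=(y-x-1)^2-4x$. If $c$ lies on the coordinate triangle but not on the conic, then $g$ becomes a square and $\langle u,ug\rangle$ is isotropic. Otherwise the five coefficients are units at $c$. The residue field is finite or a global function field, so the reduction of $q$ is isotropic, and Hensel's lemma applies.
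\end{proof}

In dimension $5$ there is no other obstruction.

\begin{cor}
Suppose that $k$ has odd characteristic. Let $q$ be a quadratic form of dimension $5$ over $F$ which is isotropic over the completion at every divisorial valuation, and let $\alpha$ be the class of its even Clifford algebra. Then $q$ is isotropic if and only if $o(\alpha)=0$.
\end{cor}
\begin{proof}
The even Clifford algebra of an isotropic form of dimension $5$ has index at most $2$. So $o(\alpha)$ is defined, and it vanishes if $q$ is isotropic. Conversely, if $o(\alpha)=0$, then $\ind(\alpha)\leq2$ by part (1) of the Theorem, or by Theorem \ref{T:index} when $\alpha$ is unramified. Hence $q$ is a neighbor of a $3$-fold Pfister form \cite[Chapter X, \S4]{Lam}. This Pfister form is hyperbolic over every divisorial completion, so its class in $\H^3(F,\Z/2)$ is unramified. The unramified $\H^3$ of a smooth projective surface over a finite field vanishes \cite{Kato}. The Pfister form is therefore hyperbolic, and $q$ is isotropic.
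\end{proof}

\end{document}
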